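\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\reach}{\xrightarrow{*}}

\begin{document}
\title{Stabilization time results\\for population protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
  We determine the predicates that a population protocol with a fixed
  number of states can stably compute in sublinear expected time. They
  are the counting predicates, that is, the Boolean combinations of
  conditions ``at least $\theta$ agents have input $\sigma$''. Every
  other predicate needs linear time, even when the protocol starts
  with leaders. So do functions such as halving, minimum and maximum.
  Every counting predicate has a leaderless protocol that stabilizes
  in expected time $O(\log n)$. For predicates, this answers two
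  questions of Belleville, Doty and Soloveichik. The lower bounds use a
  split that resembles the division of a Petri net into a small core and storehouses of
  interchangeable tokens, used by Praveen and Lodaya for model
  checking.
\end{abstract}

\section{Introduction}
Population protocols \cite{AADFP06} model large collections of
anonymous finite state agents that interact in random pairs. They are
Petri nets in which every transition takes two tokens and returns two.
Their expressive power is understood: they compute exactly the
semilinear predicates \cite{AAER07}. Their speed is less well
understood. Every semilinear predicate can be computed in time linear
in the number $n$ of agents \cite{AAE08,CGHE24}, and the presence or
absence of an input symbol can be detected in time $O(\log n)$. We ask
for the exact boundary between the fast and the slow predicates.

\paragraph{Stabilization time.}
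We recall the notions involved. One unit of time is $n$ interactions.
An execution has \emph{converged} once its output never changes again.
It has \emph{stabilized} once no continuation, however unlikely, can
change the output. A \emph{leader} is an extra agent that starts in a
special state. Angluin, Aspnes and Eisenstat \cite{AAE08} showed that
with a leader, every semilinear predicate has a protocol that
converges in polylogarithmic time. Their protocols rely on a slow
backup computation and do not stabilize that fast.

Belleville, Doty and Soloveichik \cite{BDS17} proved that
\emph{leaderless} protocols need linear time to stabilize, unless the
predicate is constant on the inputs that are large in every
coordinate. They left two questions open. Can a leader make
stabilization faster? And how fast can the remaining predicates be
computed, the simplest being ``at least two agents have input
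$\sigma$''? To our knowledge, neither has been answered since.

\paragraph{Results.}
The number of states is independent of $n$ throughout. We begin with
the lower bounds, which allow any fixed multiset of leaders.
\begin{itemize}
  \item A predicate that is not a counting predicate needs expected
    stabilization time $\Omega(n)$. The bound holds on \emph{every}
    input whose answer is changed by one more copy of an already
    frequent symbol (Theorem~\ref{thm:lower}). Thus a leader does not
    help with majority, equality or parity.
  \item The same bound holds for computing $\lfloor x/2\rfloor$,
    $\min(x,y)$, $\max(x,y)$ and $\max(x-y,0)$
    (Theorem~\ref{thm:functions}).
\end{itemize}
All the other predicates turn out to be fast.
\begin{itemize}
  \item Every counting predicate has a leaderless protocol with
    expected stabilization time $O(\log n)$
    (Theorem~\ref{thm:upper}).
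\end{itemize}
So no predicate has an optimal stabilization time strictly between
logarithmic and linear.

\paragraph{Perspective.}
We take the term \emph{storehouse} from the model checking algorithm of Praveen and
Lodaya for $1$-safe Petri nets with a small vertex cover \cite{PL11}.
They follow a bounded core of places exactly. The other places are
pooled into storehouses, where only the number of tokens matters and
each initial token can be spent once. A run can then be rebuilt by
changing which tokens pay for its transitions.

Both of our bounds have features that resemble this. For the lower bound, the core
consists of the states with few agents, and so it can contain the
leaders. We show that a fast run can be rebuilt to absorb one more
input agent, at the expense of the storehouses and without changing
the final core. For the upper bound, each relevant input agent owns a
token that it can spend once, and spent tokens certify a count. There
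are also differences from \cite{PL11}. Our core changes along the run,
and a pumping lemma takes the place of their integer programs.

\paragraph{Related work.}
Chen, Cummings, Doty and Soloveichik \cite{CCDS17} introduced
bottleneck arguments and the transition ordering lemma, of which our
Lemma~\ref{lem:order} is a variant. They showed that only presence and
absence can be decided if a protocol must be fast from \emph{every}
reachable configuration. Our protocol does have slow configurations,
but it reaches them with probability $O(1/n)$.

Doty and Soloveichik \cite{DS18} developed the method to prove that
stable leader election needs linear time. It was extended in
\cite{BDS17}, and to slowly growing state spaces in \cite{AAEGR17}.
These proofs start from configurations in which every state present is
frequent, and they combine several such populations. A unique leader
rules out both steps. We use instead the embedding of Petri net runs
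due to Jan\v{c}ar \cite{Jancar90} and Leroux \cite{Leroux11}.

Phase clocks, and the pairing of a fast protocol with a slow backup,
come from \cite{AAE08}. Clocks driven by several agents are due to
G\k{a}sieniec and Stachowiak \cite{GS18}, and coins extracted from the
scheduler are used in \cite{AAEGR17}. Kosowski and Uzna\'nski
\cite{KU18} obtained fast convergence without a leader. Our lower
bounds concern stabilization only.

\section{Preliminaries}

\subsection{Population protocols}
Let $\Sigma$ be a finite input alphabet. A \emph{protocol} has a
finite set $Q$ of states and a transition function
$\delta:Q^2\to Q^2$. A \emph{configuration} $M\in\N^Q$ gives the
number of agents in each state. We write $e_q$ for a unit vector. For
$B\subseteq Q$, we identify $\N^B$ and $\Z^B$ with the vectors that
vanish outside $B$.

If $\delta(p,q)=(p',q')$ and $M\ge e_p+e_q$, there is a \emph{step}
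from $M$ to $M-e_p-e_q+e_{p'}+e_{q'}$. A \emph{run} is a finite
sequence of steps, and $\reach$ denotes reachability. Extra agents can
stay idle, so $M\reach M'$ implies $M+z\reach M'+z$ for all
$z\in\N^Q$.

The initial configuration for an input $v\in\N^\Sigma$ is
\[ I(v)=L+\sum_{\sigma\in\Sigma}v(\sigma)\,\iota(\sigma), \]
where $L\in\N^Q$ is the multiset of \emph{leaders} and each
$\iota(\sigma)\in\N^Q$ is nonzero. In the usual model, and in our
upper bound, $\iota(\sigma)$ is a single agent. The protocol is
\emph{leaderless} if $L=0$. We consider only inputs for which $I(v)$
has $n\ge2$ agents.

In a random execution, each step is performed by an ordered pair of
distinct agents, the \emph{initiator} and the \emph{responder}, chosen
uniformly and independently. \emph{Time} is the number of steps
divided by $n$.

\subsection{Predicates}
Every state has an output in $\{0,1\}$. Let $D_b$ be the set of
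configurations from which no configuration containing an agent with
output $1-b$ is reachable. This set is downward closed. A
configuration in $D_0\cup D_1$ is \emph{stable}.

\begin{definition}[Stable computation]
  A protocol computes $\varphi:\N^\Sigma\to\{0,1\}$ if for every input
  $v$, every configuration reachable from $I(v)$ can reach
  $D_{\varphi(v)}$. Its stabilization time on $v$ is the time at which
  the random execution from $I(v)$ first becomes stable.
\end{definition}
In particular, if $I(v)$ can reach $D_b$, then $\varphi(v)=b$.

\begin{definition}[Counting predicate, sensitive input]
  A predicate $\varphi$ is a counting predicate if for some $k$, the
  value $\varphi(v)$ depends only on the numbers $\min(v(\sigma),k)$,
  $\sigma\in\Sigma$. An input $v$ is $k$-sensitive if some $\sigma$
  satisfies $v(\sigma)\ge k$ and $\varphi(v)\ne\varphi(v+e_\sigma)$.
\end{definition}
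If there is no $k$-sensitive input, we can lower the coordinates above
$k$ one unit at a time without changing $\varphi$. Hence a predicate
that is not a counting predicate has $k$-sensitive inputs for every
$k$.

\subsection{Cores and storehouses}
We work with families indexed by an infinite set $J\subseteq\N$. To
\emph{thin} $J$ is to replace it by an infinite subset.

\begin{definition}[Core, storehouse]
  A family $(M_j)_{j\in J}$ of vectors of natural numbers is regular
  if every coordinate is constant or strictly increasing in $j$. The
  constant coordinates form its core. The others are its storehouses.
\end{definition}
Every family can be made regular by thinning. Further thinning changes
neither the core nor the storehouses.

\begin{proposition}\label{prop:core}
  Let $(M_j)$ be a regular family in a downward closed set $D$. Every
  configuration that agrees with the $M_j$ on the core is in $D$.
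\end{proposition}
\begin{proof}
  Such a configuration is below $M_j$ for all large $j$. \qed
\end{proof}

The next lemma is known \cite{Jancar90,Leroux11}. We prove it in the
form that we need.

\begin{lemma}\label{lem:pump}
  Suppose $M_j\reach M'_j$ for $j\in J$. After thinning, all $i<j$ in
  $J$ satisfy $M_i\le M_j$, $M'_i\le M'_j$ and
  \[ M_i+\lambda(M_j-M_i)\reach M'_i+\lambda(M'_j-M'_i)
     \qquad\text{for all }\lambda\in\N. \]
\end{lemma}
\begin{proof}
  Fix a run for each $j$. Write it as a word with one letter $(A,t)$
  per step, where $A$ is the configuration before the step and
  $t\in Q^2$ is the interacting pair of states. Put $(A,t)\le(A',t')$
  if $A\le A'$ and $t=t'$. By the lemmas of Dickson and Higman
  \cite{Higman52}, we can thin $J$ so that for $i<j$ we have
  $M_i\le M_j$ and $M'_i\le M'_j$, and word $i$ is dominated letter by
  letter by a subsequence of word $j$.

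  Let run $i$ be $A_0\to\dots\to A_m$. The step of run $j$ matched
  with its $l$th step leads from $A_{l-1}+u_l$ to $A_l+u_l$ for some
  $u_l\ge0$. Put $u_0=M_j-M_i$ and $u_{m+1}=M'_j-M'_i$. The unmatched
  parts of run $j$ show that $A_l+u_l\reach A_l+u_{l+1}$ for
  $0\le l\le m$. Using this $\lambda$ times, on one copy of $u_l$
  after another, gives $A_l+\lambda u_l\reach A_l+\lambda u_{l+1}$.
  The steps of run $i$ join these runs together. \qed
\end{proof}

\section{Lower bounds for protocols with leaders}

\subsection{Predicates and bottlenecks}
A step from $M$ by agents in states $p$ and $q$ is a
\emph{$k$-bottleneck} if $M(p)\le k$ and $M(q)\le k$.

\begin{proposition}\label{prop:slow}
  Suppose every run from $I(v)$ to a stable configuration contains a
  $k$-bottleneck. Then the probability of stabilizing within time $t$
  is at most $tk^2|Q|^2/(n-1)$, and the expected stabilization time is
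  at least $(n-1)/(2k^2|Q|^2)$.
\end{proposition}
\begin{proof}
  At most $k|Q|$ agents are in states of count at most $k$. So each
  step is a $k$-bottleneck with probability at most
  $\beta=k^2|Q|^2/(n(n-1))$, and the execution stabilizes within $s$
  steps with probability at most $s\beta$. The expected number of
  steps is therefore at least
  $\sum_{s\ge0}\max(0,1-s\beta)\ge1/(2\beta)$. \qed
\end{proof}

We now read runs without bottlenecks backwards. We start from the
storehouses of the final configuration and add one state at a time. An
agent in the new state can be moved into the earlier states by a
partner taken from a storehouse.

\begin{lemma}\label{lem:order}
  Let $X\subseteq Q$. For $j\in J$, let $\rho_j$ be a run without a
  $j$-bottleneck that starts with at least $j$ agents in each state of
  $X$. After thinning, there are sets $B_0\subset\dots\subset B_m$
  with $X\subseteq B_m$, and regular families
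  $(M^m_j),\dots,(M^0_j)$ of configurations occurring in this order on
  $\rho_j$, with the following properties.
  \begin{enumerate}
    \item $M^0_j$ is the last configuration of $\rho_j$, and $B_0$ is
      the set of storehouses of $(M^0_j)$.
    \item For $1\le h\le m$, all storehouses of $(M^h_j)$ are in
      $B_{h-1}$, and $B_h=B_{h-1}\cup\{s_h\}$ for a state
      $s_h\notin B_{h-1}$.
    \item For $1\le h\le m$, there is a storehouse $r_h$ of $(M^h_j)$
      such that an interaction of $s_h$ and $r_h$, in one of the two
      orders, puts both agents into states of $B_{h-1}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Make the last configurations regular. This defines $(M^0_j)$ and
  $B_0$. Suppose $(M^h_j)$ and $B_h$ have been constructed and
  $X\not\subseteq B_h$. Call an agent an \emph{outsider} if its state
  is not in $B_h$. All storehouses of $(M^h_j)$ are in $B_h$, so the
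  number of outsiders in $M^h_j$ is a constant $\kappa$. Discard the
  indices $j\le\kappa+2$.

  The run $\rho_j$ starts with more than $\kappa$ outsiders. Hence
  some step before $M^h_j$ takes their number from above $\kappa$ to
  at most $\kappa$. Let $M^{h+1}_j$ be the configuration just before
  such a step. It has at most $\kappa+2$ outsiders.

  The step is not a $j$-bottleneck, so one participant is in a state
  $r$ with $M^{h+1}_j(r)>j>\kappa+2$. Thus $r\in B_h$. The number of
  outsiders falls, so the other participant is in a state
  $s\notin B_h$, and both end in $B_h$. Thin $J$ so that this
  interaction is the same for all $j$ and $(M^{h+1}_j)$ is regular.
  Then $r$ is a storehouse of this family, and no state outside $B_h$
  is. Put $s_{h+1}=s$ and $r_{h+1}=r$. The construction stops after at
  most $|Q|$ rounds. \qed
\end{proof}

The partner $r_h$ may be needed later in the run, so we cannot simply
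take it. Instead we enlarge the input along a direction in which the
run can be pumped, and withdraw one entire period of the pumping. That
period contains an agent in state $r_h$. All its other agents lie in
$B_{h-1}$, where they can be dealt with by induction.

\begin{lemma}\label{lem:absorb}
  Let $\sigma\in\Sigma$. For $j\in J$, suppose that
  $v_j(\sigma)\ge j$ and that there is a run from $I(v_j)$ to $F_j$
  without a $j$-bottleneck. After thinning, $(v_j)$ and $(F_j)$ are
  regular and the following holds for all $i<j$ in $J$. There is a
  vector $\mu\in\Z^Q$, vanishing on the core of $(F_j)$, such that for
  every $a\in\N$ and all sufficiently large $\lambda$,
  \[ I\bigl(v_i+\lambda(v_j-v_i)+ae_\sigma\bigr)\reach
     F_i+\lambda(F_j-F_i)+a\mu . \]
\end{lemma}
\begin{proof}
  Apply Lemma~\ref{lem:order} with $X$ the support of $\iota(\sigma)$,
  so that $M^0_j=F_j$. Put $M^{m+1}_j=I(v_j)$ and make $(v_j)$
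  regular. Apply Lemma~\ref{lem:pump} successively to the families
  $M^{h+1}_j\reach M^h_j$ for $0\le h\le m$. Fix $i<j$, and write
  $M^h=M^h_i$ and $u^h=M^h_j-M^h_i$. Then
  \begin{equation}\label{eq:pump}
    M^{h+1}+\lambda u^{h+1}\reach M^h+\lambda u^h
    \qquad(0\le h\le m,\ \lambda\in\N).
  \end{equation}
  We have $u^0\in\N^{B_0}$. For $1\le h\le m$, we have
  $u^h\in\N^{B_{h-1}}$ and $u^h(r_h)\ge1$.

  We claim that for $0\le h\le m$ there is a linear map
  $\mu_h:\Z^{B_h}\to\Z^{B_0}$ such that for every $z\in\N^{B_h}$ and
  all sufficiently large $\lambda$,
  \begin{equation}\label{eq:claim}
    M^h+\lambda u^h+z\reach M^0+\lambda u^0+\mu_h(z).
  \end{equation}
  For $h=0$, take the identity. For $h\ge1$, let $\Delta$ be the
  effect of the interaction of $s_h$ and $r_h$. Put
  \[ g=z(s_h),\qquad z'=z+g\,(u^h+\Delta). \]
  The multiset $z+gu^h$ has exactly $g$ agents in state $s_h$ and at
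  least $g$ in state $r_h$. Pairing them off gives $z+gu^h\reach z'$,
  and $z'\in\N^{B_{h-1}}$. For large $\lambda$, we use this run, then
  \eqref{eq:pump} with $z'$ idle, and then the induction hypothesis:
  \begin{align*}
    M^h+\lambda u^h+z
      &\reach M^h+(\lambda-g)u^h+z'\\
      &\reach M^{h-1}+(\lambda-g)u^{h-1}+z'\\
      &\reach M^0+(\lambda-g)u^0+\mu_{h-1}(z').
  \end{align*}
  Both $g$ and $z'$ are linear in $z$. So
  $\mu_h(z)=\mu_{h-1}(z')-gu^0$ proves the claim.

  The initial configuration in the statement is
  $M^{m+1}+\lambda u^{m+1}+a\iota(\sigma)$. By \eqref{eq:pump}, it can
  reach $M^m+\lambda u^m+a\iota(\sigma)$. Since
  $\iota(\sigma)\in\N^{B_m}$, we can apply \eqref{eq:claim} and take
  $\mu=\mu_m(\iota(\sigma))$. \qed
\end{proof}

\begin{theorem}\label{thm:lower}
  Suppose a protocol, with or without leaders, computes $\varphi$.
  There is a $k$ such that for every $k$-sensitive input $v$, every
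  run from $I(v)$ to a stable configuration contains a $k$-bottleneck.
  Hence the expected stabilization time on these inputs is at least
  $(n-1)/(2k^2|Q|^2)$. If $\varphi$ is not a counting predicate, there
  are infinitely many such inputs.
\end{theorem}
\begin{proof}
  Suppose no $k$ works. Then for every $j\ge2$ there are a
  $j$-sensitive input $v_j$ and a run without a $j$-bottleneck from
  $I(v_j)$ to a stable configuration $F_j$. After thinning, there are
  fixed $\sigma$ and $b$ with $v_j(\sigma)\ge j$, $\varphi(v_j)=b$ and
  $\varphi(v_j+e_\sigma)=1-b$. Thus $F_j\in D_b$. Apply
  Lemma~\ref{lem:absorb}.

  For each $j$, also choose a run from $I(v_j+e_\sigma)$ to some
  $F'_j\in D_{1-b}$. Make $(F'_j)$ regular and apply
  Lemma~\ref{lem:pump} to these runs. Fix $i<j$ and a large $\lambda$,
  and put $w=v_i+\lambda(v_j-v_i)+e_\sigma$. The two lemmas give
  \[ I(w)\reach F_i+\lambda(F_j-F_i)+\mu
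     \qquad\text{and}\qquad
     I(w)\reach F'_i+\lambda(F'_j-F'_i). \]
  By Proposition~\ref{prop:core}, the first configuration reached is
  in $D_b$ and the second is in $D_{1-b}$. So $\varphi(w)$ equals both
  $b$ and $1-b$, a contradiction. The time bound is
  Proposition~\ref{prop:slow}. \qed
\end{proof}

For parity, every large input is $k$-sensitive. For the majority
predicate $x>y$, so is every large input with $x-y\in\{0,1\}$.

\subsection{Functions and bottlenecks}
To compute a function $f:\N^\Sigma\to\N$, a protocol uses the number
of agents in a designated state $o$. A configuration is now
\emph{stable} if no run from it changes this number. The stable
configurations again form a downward closed set. We require that every
configuration reachable from $I(v)$ can reach a stable $F$ with
$F(o)=f(v)$. Blank agents that make room for the output can be
included in the multisets $\iota(\sigma)$, or supplied through a
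symbol on which $f$ does not depend. Write
\[ \partial^2_\sigma f(v)=f(v+2e_\sigma)-2f(v+e_\sigma)+f(v). \]

\begin{theorem}\label{thm:functions}
  Suppose a protocol, with or without leaders, computes $f$. There is
  a $k$ such that the expected stabilization time is at least
  $(n-1)/(2k^2|Q|^2)$ on every input $v$ for which some $\sigma$
  satisfies $v(\sigma)\ge k$ and $\partial^2_\sigma f(v)\ne0$.
\end{theorem}
\begin{proof}
  By Proposition~\ref{prop:slow}, it suffices to find $k$ such that
  all stabilizing runs on these inputs contain a $k$-bottleneck.
  Suppose there is none. As before, we obtain $\sigma$, inputs $v_j$
  with $\partial^2_\sigma f(v_j)\ne0$, and stable configurations $F_j$
  to which Lemma~\ref{lem:absorb} applies. For $a=0,1,2$, choose runs
  from $I(v_j+ae_\sigma)$ to stable configurations. Make their last
  configurations regular and apply Lemma~\ref{lem:pump}.

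  Fix $i<j$ and put $w_\lambda=v_i+\lambda(v_j-v_i)$. The pumped runs
  end in stable configurations by Proposition~\ref{prop:core}. Hence
  each $f(w_\lambda+ae_\sigma)$ is an affine function of
  $\lambda\in\N$, and so is $\partial^2_\sigma f(w_\lambda)$. For
  large $\lambda$ and $a=0,1,2$, Lemma~\ref{lem:absorb} and
  Proposition~\ref{prop:core} give
  \[ f(w_\lambda+ae_\sigma)
     =F_i(o)+\lambda\bigl(F_j(o)-F_i(o)\bigr)+a\mu(o). \]
  So $\partial^2_\sigma f(w_\lambda)$ vanishes for large $\lambda$,
  and therefore for all $\lambda$. At $\lambda=0$, this contradicts
  the choice of $v_i$. \qed
\end{proof}

The theorem applies to $\lfloor x/2\rfloor$ on all large inputs. It
applies to $\min(x,y)$, $\max(x,y)$ and $\max(x-y,0)$ on large inputs
with $y=x+1$.

\section{Counting predicates in logarithmic time}
Fix $\sigma\in\Sigma$ and a threshold $\theta\ge2$. We construct a
leaderless protocol for $v(\sigma)\ge\theta$. An agent with input
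$\sigma$ is called a \emph{source} and remembers this fact. Let $x$ be
the number of sources. Constants in this section may depend on
$\theta$. We assume that $n$ is large, since finitely many population
sizes do not affect the asymptotic bound.

Call the elements of $S=\{0,\dots,\theta-1\}$ \emph{slots}. If every
source may \emph{claim} only one slot and all slots have been claimed,
then $x\ge\theta$. This certificate is valid however the slots were
chosen, and it can be spread without any two sources meeting. When
there are many sources, random choices cover $S$. When there are few,
the sources first try out their choices in rounds, and claim them only
after hearing that they cover $S$.

A source makes a \emph{draw} by watching $\theta-1$ of its
interactions. The result is the number of these in which it is the
initiator. The protocol runs three parts side by side.

\paragraph{Backup.}
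Every agent holds a value in $\{0,\dots,\theta\}$, initially $1$ for a
source and $0$ otherwise. Values $(a,a')$ become $(\theta,\theta)$ if
$a+a'\ge\theta$, and $(a+a',0)$ otherwise.

\paragraph{Immediate claims.}
Every agent holds a set $C_1\subseteq S$, initially empty. A source
makes one draw, from its first $\theta-1$ interactions, and inserts
the result into its set $C_1$. Interacting agents replace their sets
$C_1$ by the union.

\paragraph{Delayed claims.}
Every agent holds sets $R,C_2\subseteq S$, initially empty, and a
\emph{phase} $p\in\N$, initially $0$. Its \emph{round} is
$\lfloor p/K\rfloor$, where $K=300$. Every source begins with a new
draw, separate from the one above. An interaction applies these rules
in order.
\begin{enumerate}
  \item If the two phases are equal and at least one agent is a
    source, both phases increase by one. Otherwise both become the
    larger of the two.
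  \item An agent whose round has increased empties $R$. If it is a
    source, it discards its draw and starts a new one.
  \item If exactly one agent is a source and its draw is unfinished,
    the interaction counts towards that draw. When a draw finishes,
    the source inserts the result into $R$.
  \item Both agents replace $R$ by the union of their sets $R$.
  \item A source that has a finished draw, has $R=S$, and has never
    used this rule before, inserts the result of its draw into $C_2$.
  \item Both agents replace $C_2$ by the union of their sets $C_2$.
\end{enumerate}
We call this the \emph{ideal} version, because its phases are
unbounded. The \emph{actual} protocol stores phases modulo $3K$. If
the difference of two residues is congruent to a number in $[-K,K]$,
the agents treat that number as the true difference. This determines
their new residues and whether their rounds increase. Otherwise they
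skip rules 1--5. The two versions agree as long as any two ideal
phases differ by at most $K$.

An agent outputs $1$ iff its backup value is $\theta$, or $C_1=S$, or
$C_2=S$. The actual protocol has a constant number of states.

\medskip
Put $\Lambda=\lceil12n\ln n\rceil$. A \emph{window} is a block of
$\Lambda$ consecutive steps. It is \emph{good} if both of the
following hold.
\begin{itemize}
  \item Every agent is linked to every other agent by a chain of
    interactions in the window, in increasing order of time.
  \item Every source has at least $\theta$ interactions in the window.
    If $x\le n/2$, it has at least $\theta$ with agents that are not
    sources.
\end{itemize}
The \emph{schedule} is the sequence of \emph{unordered} interacting
pairs. It determines the good windows and the ideal phases. Given the
schedule, the choices of initiator are independent fair bits.

\begin{proposition}\label{prop:window}
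  A given window is good with probability at least $1-2n^{-3}$.
\end{proposition}
\begin{proof}
  Fix an agent. The number $G$ of steps needed to link it to all
  agents is a sum of independent geometric variables $G_l$,
  $1\le l<n$. The success probability of $G_l$ is
  $p_l=2l(n-l)/(n(n-1))\ge l'/n$, where $l'=\min(l,n-l)$. For
  $\zeta=(1-1/(2n))^{-1}$,
  \[ \E[\zeta^{G_l}]=\frac{p_l}{p_l-1/(2n)}\le1+\frac1{l'} . \]
  The product of these bounds is at most $n^2$. Hence
  $\Pr[G>\Lambda]\le n^2e^{-\Lambda/(2n)}\le n^{-4}$.

  A fixed source has an interaction of the required kind with
  probability at least $1/n$ in each step. It has fewer than $\theta$
  of them with probability at most
  $\theta(\Lambda/n)^\theta(1-1/n)^{\Lambda-\theta}\le n^{-4}$. A
  union bound over the agents finishes the proof. \qed
\end{proof}

Let $T$ be the number of steps until all agents output $1$.

\begin{lemma}\label{lem:safe}
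  The protocol computes $v(\sigma)\ge\theta$. If $x<\theta$, the
  initial configuration is stable. If $x\ge\theta$, the protocol is
  stable after $T$ steps, and for every $t\in\N$,
  \begin{equation}\label{eq:fallback}
    \E[T]\le\E[\min(T,t)]+\Pr[T>t]\cdot O(n^2).
  \end{equation}
\end{lemma}
\begin{proof}
  Each source introduces at most one slot into the sets $C_1$, and at
  most one into the sets $C_2$. The backup values sum to $x$ until one
  of them becomes $\theta$. So if $x<\theta$, no agent ever outputs
  $1$. Also, an output never changes from $1$ to $0$.

  Let $x\ge\theta$ and start from any reachable configuration. While
  no backup value is $\theta$, some number $l\ge2$ of agents have
  positive values. With probability $l(l-1)/(n(n-1))$, the next step
  lowers $l$ or produces $\theta$. No step raises $l$ without
  producing $\theta$. So $\theta$ appears within
  $\sum_{l\ge2}n^2/(l(l-1))=n^2$ expected steps, and it reaches
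  everyone in the next good window. This proves correctness. The
  Markov property at step $t$ gives \eqref{eq:fallback}. \qed
\end{proof}

\begin{lemma}\label{lem:many}
  If $x\ge n^{1/4}$, then $\E[T]=O(n\log n)$.
\end{lemma}
\begin{proof}
  Fix a schedule whose first two disjoint windows are good. All
  immediate claims are made in the first window and reach everyone in
  the second. The draw of a source shares an interaction with at most
  $\theta-1$ other draws. So we can greedily select $x/\theta$ or more
  sources whose draws use disjoint sets of interactions. Their results
  are independent, and each equals a given slot with probability at
  least $2^{1-\theta}$. Some slot is therefore unclaimed with
  probability at most $\theta(1-2^{1-\theta})^{x/\theta}\le1/n$. Thus
  $\Pr[T>2\Lambda]=O(1/n)$, and \eqref{eq:fallback} applies. \qed
\end{proof}

It remains to treat few sources. Let $\tau_p$ be the first step after
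which some agent has ideal phase $p$, with $\tau_0=0$. Put
$\ell=\lceil\ln^2n\rceil$ and $t^*=(2K\ell+1)\Lambda$. Call the
schedule \emph{orderly} if all windows within the first $t^*$ steps
are good, and
\begin{equation}\label{eq:long}
  \tau_{p+K}>\tau_p+3\Lambda\qquad\text{for }0\le p\le K(\ell-1).
\end{equation}

\begin{lemma}\label{lem:clock}
  If $1\le x\le n^{1/4}$, the schedule is orderly with probability at
  least $1-1/n$.
\end{lemma}
\begin{proof}
  By Proposition~\ref{prop:window}, the condition on windows fails
  with probability $O(n^{-2}\ln^3n)$.

  Call phase $p$ \emph{short} if $\tau_{p+1}-\tau_p\le(n\ln n)/8$. Fix
  $p\ge1$ and condition on the history up to $\tau_p$. Let $Y_t$ be
  the number of agents of phase at least $p$ after $t$ further steps.
  Then $Y_0=2$. This number grows by one when such an agent meets an
  agent of lower phase, which has probability at most $2Y_t/n$. It can
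  also grow by two in a step involving a source, which has probability
  at most $2x/n$. Hence
  $\E[Y_{t+1}+2x]\le(1+2/n)\,\E[Y_t+2x]$, and
  \[ \E[Y_t]\le4xe^{2t/n}\le4xn^{1/4}
     \qquad\text{for }t\le(n\ln n)/8. \]
  Phase $p+1$ can first appear only when a source meets an agent of
  phase $p$. In step $t+1$, this has probability at most
  $2x\,\E[Y_t]/(n(n-1))$. Summing over $t$, phase $p$ is short with
  conditional probability at most
  $x^2n^{1/4}\ln n/(n-1)\le n^{-1/5}$.

  Any ten given positive phases are thus all short with probability at
  most $n^{-2}$. Except with probability $O(\ell n^{-2})$, every block
  of $K$ consecutive phases below $K\ell$ has at most nine short
  positive phases. Allowing for phase $0$, the block then lasts more
  than $290(n\ln n)/8>3\Lambda$ steps. This gives \eqref{eq:long}.
  \qed
\end{proof}

\begin{lemma}\label{lem:few}
  If $\theta\le x\le n^{1/4}$, then $\E[T]=O(n\log n)$.
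\end{lemma}
\begin{proof}
  Fix an orderly schedule and let $p<K\ell$. One good window after
  $\tau_p$, all agents have phase at least $p$. A source interacts in
  the following window, and creates phase $p+1$ if it does not yet
  exist. By induction on $p$, these windows lie within the first $t^*$
  steps and
  \begin{equation}\label{eq:short}
    \tau_{p+1}\le\tau_p+2\Lambda .
  \end{equation}
  Suppose the largest phase is $q$, where $K\le q\le K\ell$. By
  \eqref{eq:long}, more than $\Lambda$ steps have passed since
  $\tau_{q-K}$, so all phases are at least $q-K$. Hence the actual
  protocol agrees with the ideal one up to step $\tau_{K\ell}$.

  Consider a round $j<\ell$ and put $s=\tau_{jK}$. By \eqref{eq:long},
  all agents are in round $j$ from step $s+\Lambda$ through step
  $s+3\Lambda$. Every source finishes its draw for this round by step
  $s+2\Lambda$. By step $s+3\Lambda$, every set $R$ contains all the
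  results. Conversely, the set $R$ of an agent in round $j$ contains
  only results of round $j$. Indeed, $R$ is emptied on entering a
  round, and rule 4 is applied to agents of equal phase.

  Call a round \emph{complete} if its results cover $S$. Rule 5 is
  never used in an incomplete round. In the first complete round $j$,
  every source therefore uses it, and all slots are claimed before
  step $\tau_{(j+1)K}$. Rule 6 spreads the claims in one more window.
  By \eqref{eq:short},
  \[ T\le\bigl(2K(j+1)+1\bigr)\Lambda\le t^*. \]

  The schedule determines which interactions count towards which
  draws, and no interaction counts towards two draws of this part. So
  all their results are independent. Each round is complete with
  probability at least $\pi=2^{-\theta(\theta-1)}$, because $\theta$
  fixed sources draw $0,\dots,\theta-1$ respectively with at least
  this probability. The rounds are independent. Together with
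  Lemma~\ref{lem:clock}, this gives
  \begin{align*}
    \Pr[T>t^*]&\le1/n+(1-\pi)^\ell=O(1/n),\\
    \E[\min(T,t^*)]&\le(2K/\pi+1)\Lambda+O(t^*/n)=O(n\log n).
  \end{align*}
  Now apply \eqref{eq:fallback} with $t=t^*$. \qed
\end{proof}

\begin{theorem}\label{thm:upper}
  Every counting predicate is computed by a leaderless protocol whose
  expected stabilization time is $O(\log n)$ on all inputs.
\end{theorem}
\begin{proof}
  Lemmas~\ref{lem:safe}, \ref{lem:many} and~\ref{lem:few} prove this
  for $v(\sigma)\ge\theta$ with $\theta\ge2$. For $\theta=1$, the
  backup alone suffices, as it stabilizes by the end of the first good
  window.

  Suppose $\varphi(v)$ depends only on the numbers
  $\min(v(\sigma),k)$. Run the protocols for all $\sigma\in\Sigma$ and
  $1\le\theta\le k$ side by side. An agent estimates
  $\min(v(\sigma),k)$ by the largest $\theta$ whose protocol gives it
  output $1$, or by $0$ if there is none. It outputs the value of
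  $\varphi$ on these estimates. Once all components are stable, the
  product is stable with the correct output. Its expected
  stabilization time is at most the sum of those of the $k|\Sigma|$
  components. \qed
\end{proof}

The bound is optimal for $v(\sigma)\ge\theta$ when there is a second
input symbol. For one of the two answers, there are inputs on which
$n-O(1)$ agents start with the wrong output. All of them must
interact, which takes expected time $\Omega(\log n)$ by the coupon
collector bound. Theorems~\ref{thm:lower} and~\ref{thm:upper} together
give the classification.

\begin{corollary}
  The following are equivalent for a predicate $\varphi$.
  \begin{enumerate}
    \item Some protocol, possibly with leaders, computes $\varphi$
      with expected stabilization time $o(n)$.
    \item Some leaderless protocol computes $\varphi$ with expected
      stabilization time $O(\log n)$.
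    \item $\varphi$ is a counting predicate.
  \end{enumerate}
\end{corollary}

\section{Conclusion}
The lower bound rests on one fact: a run without bottlenecks can be
rebuilt to absorb a further input agent into its storehouses. The
output then cannot depend on the exact number of copies of a frequent
symbol. The upper bound shows that this is the only obstacle to fast
stabilization.

The constant $k$ in Theorem~\ref{thm:lower} comes from Higman's lemma,
and we give no bound on it in terms of $|Q|$. Such a bound would
extend the result to protocols with leaders whose number of states
grows slowly with $n$. For functions,
Theorem~\ref{thm:functions} gives only a necessary condition for
sublinear time, and we leave a full classification open.

\begin{thebibliography}{99}
\bibitem{AAEGR17}
D.~Alistarh, J.~Aspnes, D.~Eisenstat, R.~Gelashvili, and R.~L. Rivest.
Time-space trade-offs in population protocols. In \emph{SODA}, 2017.

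\bibitem{AADFP06}
D.~Angluin, J.~Aspnes, Z.~Diamadi, M.~J. Fischer, and R.~Peralta.
Computation in networks of passively mobile finite-state sensors.
\emph{Distributed Computing}, 18(4), 2006.

\bibitem{AAE08}
D.~Angluin, J.~Aspnes, and D.~Eisenstat.
Fast computation by population protocols with a leader.
\emph{Distributed Computing}, 21(3), 2008.

\bibitem{AAER07}
D.~Angluin, J.~Aspnes, D.~Eisenstat, and E.~Ruppert.
The computational power of population protocols.
\emph{Distributed Computing}, 20(4), 2007.

\bibitem{BDS17}
A.~Belleville, D.~Doty, and D.~Soloveichik.
Hardness of computing and approximating predicates and functions with
leaderless population protocols. In \emph{ICALP}, 2017.

\bibitem{CCDS17}
H.-L. Chen, R.~Cummings, D.~Doty, and D.~Soloveichik.
Speed faults in computation by chemical reaction networks.
\emph{Distributed Computing}, 30(5), 2017.

\bibitem{CGHE24}
P.~Czerner, R.~Guttenberg, M.~Helfrich, and J.~Esparza.
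Fast and succinct population protocols for Presburger arithmetic.
\emph{Journal of Computer and System Sciences}, 140, 2024.

\bibitem{DS18}
D.~Doty and D.~Soloveichik.
Stable leader election in population protocols requires linear time.
\emph{Distributed Computing}, 31(4), 2018.

\bibitem{GS18}
L.~G\k{a}sieniec and G.~Stachowiak.
Fast space optimal leader election in population protocols.
In \emph{SODA}, 2018.

\bibitem{Higman52}
G.~Higman. Ordering by divisibility in abstract algebras.
\emph{Proceedings of the London Mathematical Society} (3), 2, 1952.

\bibitem{Jancar90}
P.~Jan\v{c}ar.
Decidability of a temporal logic problem for Petri nets.
\emph{Theoretical Computer Science}, 74(1), 1990.

\bibitem{KU18}
A.~Kosowski and P.~Uzna\'nski.
Population protocols are fast. arXiv:1802.06872, 2018.

\bibitem{Leroux11}
J.~Leroux.
Vector addition system reachability problem: a short self-contained
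proof. In \emph{POPL}, 2011.

\bibitem{PL11}
M.~Praveen and K.~Lodaya.
Parameterized complexity results for 1-safe Petri nets.
In \emph{CONCUR}, 2011. arXiv:1106.2122.
\end{thebibliography}
\end{document}
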